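\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\vac}{\mathbf 1}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Sl}{Sl}
\DeclareMathOperator{\Hom}{Hom}

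\title[Whittaker modules for $\mathcal W^k(\mathfrak g,f)$]{Whittaker modules for the
affine $W$-algebras $\mathcal W^k(\mathfrak g,f)$ via formal free field realizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study Whittaker modules for $\W^k(\g,f)$, where the simple Lie algebra $\g$,
the nilpotent element $f$ and the level $k$ are arbitrary. The type of such a
module is a point $x=x_s+x_n$ of the Slodowy slice. We prove that the formal
completion of $\W^k(\g,f)$ at $x$ is the completed tensor product of a
$\beta\gamma$-system and the $W$-algebra of $(\g^{x_s},x_n)$. This is a chiral
analogue of Losev's decomposition theorem. We also prove that the Whittaker
modules of a vertex algebra depend only on its completion. Together these
results give an isomorphism of module categories. We deduce inverse Hamiltonian
reduction of modules for every pair of comparable nilpotent orbits in every type.
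We also classify the irreducible Whittaker modules of generic type, both for
$\W^k(\g,f)$ at noncritical level and for admissible affine vertex algebras and
their reductions.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Vertex algebra methods give irreducible Whittaker modules for affine Lie algebras
\cite{ALZ16,A19} and for orbifolds \cite{ALPY19,ALPTY25}. Whittaker vectors for
$W$-algebras occur in gauge theory and topological recursion \cite{BBCC24}.
Adamovi\'c and Yu \cite{AY26} recently studied the modules generated by these
vectors for the principal $W$-algebra of $\mathfrak{sl}_3$. They restrict modules
along two free field embeddings and show that, under a nondegeneracy condition, no
new submodules appear. For affine Lie algebras, irregular modules with regular
semisimple leading term are compared with Wakimoto modules in \cite{Irr26}.

These arguments start from an explicit embedding. For a non-principal
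$W$-algebra the leading term can be nilpotent, and the Miura and Wakimoto maps
degenerate there. One would then like to embed $\W^k(\g,f)$ in the tensor product
of free fields with $\W^k(\g,f')$, where the orbit of $f'$ is larger. Such
\emph{inverse Hamiltonian reductions} were constructed for $\mathfrak{sl}_2$
\cite{A19}, following Semikhatov, for $\mathfrak{sl}_3$ \cite{AKR21,ACG24}, in
type $A$ \cite{Fe24,BN25}, and in some further cases. We know of no construction
for a general pair of orbits. In this paper we show that, for Whittaker modules,
the embedding can be replaced by an isomorphism of formal completions, and that
this isomorphism always exists.

All modules are weak modules. For $a\in V$ of conformal weight $\Delta_a$ we write
$Y(a,z)=\sum_na(n)z^{-n-\Delta_a}$. Let $p$ be a positive rational number and $x$
a point of the associated variety $X_V$. We say that $w\neq0$ is a
\emph{Whittaker vector of order $p$ and type $x$} if
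\begin{equation}\label{eq:whit}
a(n)w=0\quad(n>p\Delta_a),\qquad a(p\Delta_a)w=x(a)w
\end{equation}
for all homogeneous $a$. It is enough to impose this on strong generators, so all
the Whittaker vectors of \cite{AY26} are included. We write $\Wh_p(V,x)$ for the
category of modules generated by such vectors, and $\Wh^\sigma_p(V,x)$ for its
analogue for $\sigma$-twisted modules.

Let $\g$ be simple, with adjoint group $G$, and let $(e,h,f)$ be an
$\mathfrak{sl}_2$-triple or zero. The associated variety of $\W^k(\g,f)$ is
$\mathbb S_f=f+\g^e$. Put $\theta=\exp(-\pi i(p+1)\ad h)$. A Whittaker vector of
type $x\in\mathbb S_f$ can exist only if
\begin{equation}\label{eq:compatible}
\theta x=e^{2\pi ip}x .
\end{equation}
This holds for every $x$ when $p$ is an odd integer. Let $x=x_s+x_n$ be the
Jordan decomposition, and put
\[
\fl=\g^{x_s},\qquad
\kappa'(a,b)=k(a|b)+\tfrac12\operatorname{tr}_{\g/\fl}(\ad a\ad b)\quad(a,b\in\fl).
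\]
Let $\F(E)$ be the $\beta\gamma$-system on a symplectic space $E$ of dimension
$\dim Gx-\dim Gf$.

\begin{theorem}[cf.~Theorems~\ref{thm:formal} and~\ref{thm:main}]\label{intro:main}
Let $k\in\CC$ and $x\in\mathbb S_f$. The formal completion of $\W^k(\g,f)$ at $x$
is isomorphic to the completion of $\F(E)\otimes\W^{\kappa'}(\fl,x_n)$ at the
origin. For every $p$ satisfying \eqref{eq:compatible}, there is an isomorphism
of categories
\[
\Wh_p\bigl(\W^k(\g,f),x\bigr)\cong
\Wh^{\sigma'}_p\bigl(\F(E)\otimes\W^{\kappa'}(\fl,x_n),0\bigr)
\]
which preserves underlying vector spaces, submodules and Whittaker vectors. The
automorphism $\sigma'$ is given by \eqref{eq:sigma}, and is trivial when $p$ is
an odd integer.
\end{theorem}

For nilpotent $x$, the theorem passes to the Drinfeld--Sokolov reductions
$H_f(V)$ of quotients $V$ of $V^k(\g)$. This gives inverse reduction of modules
in all types.

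\begin{theorem}[cf.~Corollary~\ref{cor:inverse}]\label{intro:inverse}
Let $V$ be $V^k(\g)$, or any quotient of it if $k\neq-h^\vee$. Let
$f\in\overline{Gf'}$ with $f'$ nilpotent, and let $\dim E=\dim Gf'-\dim Gf$. For
every finitely generated $H_{f'}(V)$-module $M$, the space $\F(E)\otimes M$ has
the structure of a Whittaker $H_f(V)$-module whose submodules are exactly the
spaces $\F(E)\otimes M'$, with $M'$ a submodule of $M$. In particular, it is
irreducible if and only if $M$ is irreducible.
\end{theorem}

For generic types we obtain a classification. Let $L_k(\g)$ be the simple
affine vertex algebra. If $k$ is admissible, its associated variety is the closure
of a nilpotent orbit $\mathbb O_k$ \cite{Ar15a}.

\begin{theorem}[cf.~Theorems~\ref{thm:semisimple} and~\ref{thm:admissible}]
Let $x\in\mathbb S_f$ satisfy \eqref{eq:compatible}.
\begin{enumerate}
\item If $k\neq-h^\vee$ and $x$ is regular semisimple, then
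$\Wh_p(\W^k(\g,f),x)$ is equivalent to the category of modules over the tensor
product of an explicit Weyl algebra with a polynomial ring.
\item If $k$ is admissible and $x\in\mathbb O_k$, then the irreducible modules in
$\Wh_p(H_f(L_k(\g)),x)$ are parametrized by pairs $(P,N)$. Here $P$ is an
irreducible module over an explicit Weyl algebra, and $N$ is one of the finitely
many irreducible $\sigma'$-twisted modules for $H_x(L_k(\g))$.
\end{enumerate}
\end{theorem}

The proofs rest on two results about general vertex algebras. The first splits
free fields off a formal completion (Theorem~\ref{thm:split}). The second says
that $\Wh_p^\sigma(V,x)$ depends only on the completion of $V$ at $x$ and one of
its symmetries (Theorem~\ref{thm:local}). We do not obtain closed formulas for
our isomorphisms, nor embeddings into uncompleted free field algebras.
Irreducible modules which contain no Whittaker vector are not treated.

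The models for our decomposition are Weinstein's splitting theorem \cite{We83}
and Losev's theorem for finite $W$-algebras \cite{Lo10}. The idea of describing a
vertex algebra by free fields and a smaller vertex algebra attached to a point of
$X_V$ is due to Beem, Meneghelli and Rastelli \cite{BMR19}. Localization of
vertex algebras in an $\hbar$-adic setting is developed in \cite{AKM15} and used
in \cite{BN25}. In Section~4 we use a twisted form of Li's $\phi$-coordinated
modules \cite{Li11} and a filtration modelled on those of \cite{AY26}.

\subsection*{Notation}
\begin{itemize}
\item $R_V=V/C_2(V)$, and $X_V$ is the set of algebra homomorphisms $R_V\to\CC$,
regarded as functionals on $V$.
\item $0\in X_V$: the point which vanishes on all vectors of positive weight. In
$\mathbb S_f$ it is the point $f$.
\item $\widehat V_x$: the formal completion of $V$ at $x\in X_V$.
\item $\Sl(A)$: the slice of a formal vertex algebra $A$.
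\end{itemize}
Table~\ref{tab:cases} lists the main cases of Theorem~\ref{intro:main}.

\begin{table}[htbp]
\centering\small
\caption{Formal realizations and their explicit prototypes.}\label{tab:cases}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{lll}
\hline
Type $x$ & $\W^{\kappa'}(\fl,x_n)$ & Prototype\\
\hline
regular semisimple & Heisenberg vertex algebra & Miura and Wakimoto maps\\
regular & principal $W$-algebra of $\fl$ & the map $\nu_k$ in \cite{AY26}\\
semisimple & $V^{\kappa'}(\fl)$ & parabolic Wakimoto map\\
nilpotent & $\W^k(\g,x)$ & inverse Hamiltonian reduction\\
\hline
\end{tabular}
\end{table}

Section~2 recalls $W$-algebras and two BRST complexes. Section~3 introduces
formal completions and proves the splitting theorem. Section~4 extends Whittaker
modules to the completion. Section~5 computes the completions of $W$-algebras.
The results on modules are proved in Section~6.

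\section{The $W$-algebras $\W^\kappa(\g,f)$}

In this section we fix conventions and state the facts about quantum Hamiltonian
reduction which we use.

For a finite-dimensional superspace $E$ with an even super-skew-symmetric form
$\omega$, possibly degenerate, let $\F(E)$ be the vertex superalgebra freely
generated by $E$ with
\begin{equation}\label{eq:free}
\xi_{(n)}\eta=\delta_{n,0}\,\omega(\xi,\eta)\vac\qquad(n\geq0).
\end{equation}
If $E$ is even and symplectic, we give $\F(E)$ the conformal vector for which $E$
has weight $\frac12$.

Let $\g$ be a reductive Lie algebra with a nondegenerate invariant symmetric form
$(\,|\,)$, and let $\kappa$ be any invariant symmetric form. We use $(\,|\,)$ to
identify $X_{V^\kappa(\g)}=\g^*$ with $\g$. For simple $\g$, we take the
normalized form and write $k$ for $\kappa=k(\,|\,)$.

\subsection{The Drinfeld--Sokolov complex}\label{ss:DS}
Let $\g=\bigoplus_{j\in\frac12\ZZ}\g_j$ be the grading by $\frac12\ad h$, and put
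$\fn=\g_{>0}$. Let $u_\alpha$ be a homogeneous basis of $\fn$ with structure
constants $N_{\alpha\beta}^\gamma$. Let $\Lambda(\fn)$ be the free fermion algebra
with generators $b_\alpha,c^\alpha$ of ghost degrees $-1,1$. Equip $\g_{1/2}$
with the form $-(f|[\,\cdot\,,\cdot\,])$, and let $\Phi_\alpha\in\F(\g_{1/2})$ be
the projection of $u_\alpha$. Put
\[
\begin{gathered}
C=V^\kappa(\g)\otimes\F(\g_{1/2})\otimes\Lambda(\fn),\qquad d=Q_{(0)},\\
Q=\sum_\alpha\bigl(u_\alpha-(f|u_\alpha)+\Phi_\alpha\bigr)c^\alpha
-\frac12\sum_{\alpha,\beta,\gamma}N_{\alpha\beta}^\gamma\,b_\gamma c^\alpha c^\beta .
\end{gathered}
\]
Then $\W^\kappa(\g,f)=H^0(C,d)$ \cite{KRW03}. Replacing $V^\kappa(\g)$ by a module
$M$ gives a complex $C(M)$, and $H_f(M)=H^0(C(M),d)$. We use the following
results.

\begin{enumerate}
\item[(W1)] \cite{KW04,DSK06} The algebra $\W^\kappa(\g,f)$ is strongly generated
by finitely many vectors whose weights lie in $1+\frac12\ZZ_{\geq0}$. Take the
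class of a cocycle in $R_C$, set the free fields equal to zero, and restrict to
$\mathbb S_f$. This gives an isomorphism $R_{\W^\kappa(\g,f)}\cong\CC[\mathbb S_f]$.
\item[(W2)] \cite[Section~4]{Ar15a} Let $\g$ be simple and $I\subset V^\kappa(\g)$
a graded ideal. Then $H_f(I)$ is an ideal of $\W^\kappa(\g,f)$ with quotient
$H_f(V^\kappa(\g)/I)$. Put $\bar I=I/t^{-2}\g[t^{-1}]I$. The same restriction map
$H_f(I)\to\bar I\otimes_{\CC[\g]}\CC[\mathbb S_f]$ is surjective.
\end{enumerate}

At noncritical level $C$ has a conformal vector whose modes $L_n$ commute with
$d$, and $\g_j$ has weight $1-j$. For $n\geq-1$, the Sugawara part of $L_n$ acts
on $V^\kappa(\g)$ by $-t^{n+1}\partial_t$. Hence these $L_n$ are defined for all
$\kappa$, and their relations extend to all $\kappa$ by continuity. Thus
$\W^\kappa(\g,f)$ is always quasi-conformal in the sense of
\cite[Section~6.3]{FBZ04}, with half-integral weights allowed.

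\subsection{The parabolic complex}\label{ss:par}
Let $\fl\oplus\fn$ be a parabolic subalgebra with Levi factor $\fl$ and
nilradical $\fn$. Put $C=V^\kappa(\g)\otimes\Lambda(\fn)$, and define $d$ as
above, omitting $(f|u_\alpha)$ and $\Phi_\alpha$. For $a\in\fl$, let $\hat a$ be
the sum of $a$ and the quadratic ghost current given by the action of $a$ on
$\fn$. These currents have level
\begin{equation}\label{eq:level}
\kappa'(a,b)=\kappa(a,b)+\operatorname{tr}_{\fn}(\ad a\ad b)
=\kappa(a,b)+\tfrac12\operatorname{tr}_{\g/\fl}(\ad a\ad b).
\end{equation}
We have $\hat a_{(0)}Q=0$, since $Q$ is $\fl$-invariant. The higher products
$\hat a_{(n)}Q$ are linear in the $c^\alpha$ and invariant under the centre of
$\fl$, so they vanish. Thus $d\hat a=0$, and we obtain a homomorphism
$V^{\kappa'}(\fl)\to H^0(C,d)$.

\section{Formal completions of vertex algebras}

In this section we complete a vertex superalgebra at a point of its associated
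variety and split free fields off the completion.

\subsection{The order filtration}
Let $V$ be a vertex superalgebra with $R_V$ finitely generated, and let
$x\in X_V$. Let $F^nV$ be the span of the monomials
\begin{equation}\label{eq:monomial}
\xi^1_{(-q_1-1)}\cdots\xi^r_{(-q_r-1)}\vac\qquad(\xi^i\in\ker x,\ q_i\geq0)
\end{equation}
whose \emph{order} $\sum_i(2q_i+1)$ is at least $n$. Then $F^nV=V$ for $n\leq0$
and $F^1V=\ker x$. The quotient $T=F^1V/F^2V$ is the cotangent space of
$\operatorname{Spec}R_V$ at $x$. It carries the form
$\omega(\xi,\eta)=x(\xi_{(0)}\eta)$.

\begin{lemma}\label{lem:filtration}
We have
\begin{equation}\label{eq:mult}
(F^iV)_{(n)}F^jV\subseteq F^{i+j-2n-2}V\qquad(n\in\ZZ),
\end{equation}
and $\gr V$ is a quotient of $\F(T)$. If $V=V^\kappa(\g)\otimes\F(E)$, then
$\gr V=\F(T)$.
\end{lemma}
\begin{proof}
We first show that $\xi_{(n)}F^jV\subseteq F^{j-2n-1}V$ for $\xi\in\ker x$. For
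$n<0$ this is the definition. For $n\geq0$, use induction on $r$ in
\eqref{eq:monomial} and
\[
[\xi_{(n)},\eta_{(-q-1)}]=\sum_{l\geq0}\binom nl(\xi_{(l)}\eta)_{(n-q-1-l)}.
\]
The component of $\xi_{(l)}\eta$ in $\ker x$ changes the order by at least
$2(q-n)+2l+1$. Its scalar component contributes only if $n-q=l\geq0$, and does not
change the order. In both cases the change is at least $2(q-n)$, as required.
The iterate formula and induction on the length of the first factor now give
\eqref{eq:mult}. Hence $\gr V$ is a vertex superalgebra, strongly generated by $T$
with the relations \eqref{eq:free}.

Let $V=V^\kappa(\g)\otimes\F(E)$. Define $P^n$ in the same way as $F^nV$, using only
the vectors $\xi=a-x(a)\vac$ with $a\in\g\oplus E$. The argument above shows that
the $P^n$ satisfy \eqref{eq:mult}. Since $P^1=\ker x$, we get $P^n=F^nV$. The
commutator of two adjacent factors in such a monomial gives shorter monomials of
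larger order. Thus $F^nV$ is spanned by the ordered monomials of order at least
$n$, and the PBW theorem gives $\gr V=\F(T)$.
\end{proof}

\begin{definition}
A \emph{formal vertex algebra} is a superspace $A=\varprojlim A/F^nA$, with
$F^0A=A=\CC\vac\oplus F^1A$, together with products $a_{(n)}b$ satisfying
\eqref{eq:mult}, the vacuum axioms and the Borcherds identity. We also require the
vertex superalgebra $\gr A$ to be strongly generated by the finite-dimensional
space $T(A)=F^1A/F^2A$. Homomorphisms are assumed to preserve the filtration.
\end{definition}

We do not require $a_{(n)}b$ to vanish for large $n$. In each infinite sum in the
Borcherds identity, the index of the outer product tends to $-\infty$. So these
sums converge, uniformly in the arguments, by \eqref{eq:mult}. In particular,
\[
\widehat V_x=\varprojlim V/F^nV
\]
is a formal vertex algebra. We write $\widehat\F(E)$ for the completion of $\F(E)$
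at $0$. A homomorphism $V\to A$ extends to $\widehat V_x$, where $x$ is its
composition with $A\to A/F^1A$.

Skew-symmetry and the commutator formula hold in $A$, and $u_{(0)}$ is a
derivation. Suppose $u\in F^2A$ is even and $u_{(0)}$ is nilpotent on $T(A)$.
Then $u_{(0)}$ is nilpotent on each $A/F^nA$, and $\exp u_{(0)}$ is an
automorphism. We call a convergent product of such automorphisms \emph{inner}.
Inner automorphisms preserve closed ideals.

We write $A=A_1\hot A_2$ if $A_1,A_2$ are commuting closed subalgebras and
$\gr A=\gr A_1\otimes\gr A_2$. The products in $A$ are then given by the usual
formula for a tensor product, so $A$ is determined by $A_1$ and $A_2$. The
completion of a tensor product has this form.

\subsection{The splitting theorem}
Let $\omega$ be nondegenerate on $E$, and let $P=\F(E)\otimes P_0$ for a vertex
superalgebra $P_0$. The operators $\xi_{(n)}$, $n\geq0$, make $P$ a module over
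the abelian Lie conformal superalgebra $\CC[\partial]\otimes E$. Its cohomology
\cite{BKV99} is computed by a complex
\[
P/\partial P\xrightarrow{\ \delta\ }\Hom(E,P)\xrightarrow{\ \delta\ }
\{\text{skew-symmetric }c_\lambda:E\otimes E\to P[\lambda]\}\xrightarrow{\ \delta\ }\cdots.
\]
Up to signs, $(\delta u)(\xi)=u_{(0)}\xi$ and
$(\delta b)_\lambda(\xi,\eta)=[b(\xi)_\lambda\eta]+[\xi_\lambda b(\eta)]$. The
equation $\delta c=0$ is the linearized Jacobi identity. The next lemma is the
classical exactness of the variational complex.

\begin{lemma}\label{lem:exact}
This complex is exact in positive degrees. The kernel of $\delta$ on
$P/\partial P$ is the image of $P_0$.
\end{lemma}
\begin{proof}
The space $\F(E)$ is a polynomial superalgebra in the creation operators, and the
$\xi_{(n)}$ with $n\geq0$ span the partial derivatives. Hence the complex is
$\Omega^\bullet/\partial\Omega^\bullet$, where $\Omega^\bullet$ is the de Rham
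complex of this polynomial superalgebra tensored with $P_0$; see
\cite{BKV99,DSK09}. Contraction with the Euler vector field commutes with
$\partial$. Its supercommutator with $\delta$ multiplies a form by its total
degree in the variables and their differentials. This degree is zero only on
$P_0$.
\end{proof}

\begin{theorem}\label{thm:split}
Let $A$ be a formal vertex algebra, and let $E\subseteq T(A)$ be a subsuperspace
on which $\omega$ is nondegenerate.
\begin{enumerate}
\item There is a lift $\iota:E\to F^1A$ satisfying \eqref{eq:free}. For any such
lift, its commutant $K$ is a formal vertex algebra with $T(K)=E^\perp$, and
$A=\widehat\F(E)\hot K$. Every closed ideal $J$ of $A$ equals
$\widehat\F(E)\hot(J\cap K)$.
\item If $D$ is a derivation with $D\iota(E)\subseteq F^2A$, then $D$ agrees on
$\iota(E)$ with $u_{(0)}$ for some $u\in F^3A$.
\item Let $E,E'$ be complements to the radical of $\omega$, with lifts
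$\iota,\iota'$ as in \textup{(1)}. Then some inner automorphism maps $\iota(E)$
onto $\iota'(E')$ and acts trivially on the radical.
\end{enumerate}
\end{theorem}
\begin{proof}
Since $\F(E)$ is simple, $P=\gr A$ has the form $\F(E)\otimes P_0$, where $P_0$ is
a quotient of $\F(E^\perp)$.

(1) Suppose that a lift $\iota$ satisfies
\[
\iota(\xi)_{(l)}\iota(\eta)-\delta_{l,0}\,\omega(\xi,\eta)\vac\in F^{n-2l}A\qquad(l\geq0).
\]
Every lift does so with $n=1$. Let $c_l(\xi,\eta)\in\gr^{n-2l}A$ be the class of
this vector. It vanishes for $2l>n$. Skew-symmetry and the commutator formula in
$A$ show that $c_\lambda=\sum_l\lambda^lc_l/l!$ is a $2$-cocycle. By
Lemma~\ref{lem:exact}, $c=\delta b$ with $b:E\to\gr^{n+1}A$. Subtract a lift of $b$
from $\iota$. The terms quadratic in $b$ lie in $F^{2n-2l}A$, so the condition now
holds with $n+1$ in place of $n$. These lifts converge to one satisfying
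\eqref{eq:free}.

Let $y_i$ be a homogeneous basis of the creation operators of $\iota(E)$, and let
$\partial_i$ be the dual annihilation operators. Taylor's formula expresses the
constant term operator as
\[
\pi=\sum_\alpha\pm\,y^\alpha\partial^\alpha/\alpha!\,.
\]
Each summand preserves the filtration. Its image lies in $F^jA$, where $j$ is the
order of $y^\alpha$, so the sum converges. The operator $\pi$ projects $A$ onto
$K$ and induces the projection $P\to P_0$. Hence $\gr K=P_0$, which gives the
decomposition. The coefficients in $K$ of $a\in A$ are multiples of the vectors
$\pi\partial^\alpha a$, and these lie in $J$ if $a$ does.

(2) Suppose that $D\iota(E)\subseteq F^nA$ with $n\geq2$. Applying $D$ to
\eqref{eq:free} shows that $D\iota$ induces a $1$-cocycle $E\to\gr^nA$. By
Lemma~\ref{lem:exact}, there is $u\in F^{n+1}A$ with
$(D-u_{(0)})\iota(E)\subseteq F^{n+1}A$. Repeat this and sum the vectors $u$.

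(3) The space $E'$ is the graph of a linear map $b$ from $E$ to the radical. Take a
suitable sum of products of elements of $E$ with elements of the radical, and lift
it to $u\in F^2A$. We can arrange that $u_{(0)}$ induces $b$ on $E$ and zero on
the radical. After applying $\exp u_{(0)}$, we may assume that $E=E'$. If
$\iota'-\iota$ takes values in $F^nA$ with $n\geq2$, its leading term is a
$1$-cocycle. So $\iota'-(\exp u_{(0)})\iota$ takes values in $F^{n+1}A$ for some
$u\in F^{n+1}A$. The product of these automorphisms converges.
\end{proof}

When $E$ is a complement to the radical, we call $K$ the \emph{slice} of $A$ and
denote it by $\Sl(A)$. Then $T(\Sl(A))$ is the radical. By (3), the slice is unique
up to an isomorphism which is the identity on the radical and respects the ideals
$J\cap K$. It does not change when $A$ is tensored with nondegenerate free fields.

\subsection{Dilations}
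Let $\zeta\in\CC^\times$. A \emph{$\zeta$-dilation} of $A$ is an automorphism
$\tau$ of the filtered space $A$ with $\tau\vac=\vac$ and
$\tau(a_{(n)}b)=\zeta^{-n-1}(\tau a)_{(n)}\tau b$.

\begin{lemma}\label{lem:average}
Let $\tau_1,\tau_2$ be $\zeta$-dilations of finite order which agree on $T(A)$ and
preserve a closed ideal $J$. Then they are conjugate by an automorphism of $A$
preserving $J$.
\end{lemma}
\begin{proof}
For $n\geq1$, let $\Gamma_n$ be the group of automorphisms $g$ with $gJ=J$ and
$(g-1)F^iA\subseteq F^{i+n}A$ for all $i$. The logarithm identifies $\Gamma_n$ with
a Lie algebra of derivations, so $\Gamma_n/\Gamma_{n+1}$ is a complex vector
space. Since $T(A)$ generates $\gr A$, we have $\tau_2\tau_1^{-1}\in\Gamma_1$.
Choose $m$ with $\tau_1^m=\tau_2^m=1$. If $\tau_2\tau_1^{-1}\in\Gamma_n$, then
$j\mapsto\tau_2^j\tau_1^{-j}$ is a $1$-cocycle of $\ZZ/m$ with values in
$\Gamma_n/\Gamma_{n+1}$, hence a coboundary. After conjugating $\tau_2$ by an
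element of $\Gamma_n$, we get $\tau_2\tau_1^{-1}\in\Gamma_{n+1}$. The product of
the conjugating elements converges.
\end{proof}

\section{Whittaker modules and formal completions}

In this section we show that the completion at $x$ acts on every Whittaker module
of type $x$. Let $V=\bigoplus_{\Delta\in\frac12\ZZ_{\geq0}}V_\Delta$ be a finitely
strongly generated quasi-conformal vertex algebra with $V_0=\CC\vac$. Let $\sigma$
be an automorphism of finite order commuting with the $L_n$. Our convention for
$\sigma$-twisted modules is $Y(a,e^{2\pi i}z)=Y(\sigma a,z)$. Fix
$p\in\mathbb Q_{>0}$.

\subsection{Whittaker vectors}
\begin{lemma}\label{lem:generators}
Let $M$ be a twisted module. Let $\Omega_p(M)$ be the space of vectors annihilated
by $a(n)$ for $n>p\Delta_a$, where $a$ runs over a set of homogeneous strong
generators. Then the same vanishing holds for all homogeneous $a$, and
$a\mapsto a(p\Delta_a)$ makes $\Omega_p(M)$ an $R_V$-module.
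\end{lemma}
\begin{proof}
By the iterate formula, $a(n)$ is a locally finite sum of products
$a^1(n_1)\cdots a^r(n_r)$ of modes of generators, with $\sum n_i=n$ and
$\sum\Delta_{a^i}\leq\Delta_a$. A commutator $[a(n),b(n')]$ is a sum of modes
$c(n+n')$ with $\Delta_c<\Delta_a+\Delta_b$. If $\sum n_i>p\sum\Delta_{a^i}$, then
$n_i>p\Delta_{a^i}$ for some $i$. Moving this factor to the right and using
induction on $\sum\Delta_{a^i}$, we see that the product annihilates $\Omega_p(M)$.

This proves the first claim. It also shows that the operators $a(p\Delta_a)$
preserve $\Omega_p(M)$ and commute on it. On this space, the only surviving term in
the iterate formula for $(a_{(-1)}b)(p\Delta_a+p\Delta_b)$ is
$a(p\Delta_a)b(p\Delta_b)$, and $(\partial a)(p\Delta_a+p)=0$.
\end{proof}

Thus the vectors satisfying \eqref{eq:whit} are the eigenvectors of $R_V$ in
$\Omega_p(M)$. Put
\begin{equation}\label{eq:tau}
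\tau=\sigma\,e^{2\pi i(p+1)L_0},\qquad\zeta=e^{2\pi ip}.
\end{equation}
A Whittaker vector of type $x$ can exist only if $x\circ\tau=x$, and we assume this
from now on. Then $\tau$ extends to a $\zeta$-dilation of $\widehat V_x$. Fix
$m\geq1$ with $\tau^m=1$ and $mp\in\ZZ$.

\subsection{A change of coordinate}
We rewrite the module axioms in the coordinate $-z^{-p}/p$. The grading then
enters only through $\tau$. Consider families of operators $a[j]$ on a space $M$,
linear in $a\in V$ and indexed by $j\in\frac1m\ZZ$, with the following properties.

\begin{enumerate}
\item[(M1)] We have $\vac[j]=\delta_{j,0}$ and $(\tau a)[j]=e^{2\pi ij}a[j]$. For
given $a$ and $v\in M$, we have $a[j]v=0$ for $j\ll0$.
\item[(M2)] For all $a,b,v,j$ there is
$\Psi\in M\otimes\CC[y^{\pm1/m},(y-1)^{-1}]$ whose expansions at $y=\infty$, at
$y=0$, and at $y=(1-p\eta)^{-1/p}$ in powers of $\eta$, are respectively
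\[
\sum_la[l]\,b[j-l]v\,y^l,\qquad\sum_lb[j-l]\,a[l]v\,y^l,\qquad
\sum_{n\in\ZZ}(a_{(n)}b)[j-p(n+1)]v\,\eta^{-n-1}.
\]
\end{enumerate}

\begin{lemma}\label{lem:coordinate}
These families correspond bijectively to the $\sigma$-twisted module structures on
$M$, with the same invariant subspaces and homomorphisms. A vector $w$ satisfies
\eqref{eq:whit} if and only if
\begin{equation}\label{eq:whit2}
a[j]w=\delta_{j,0}\,x(a)w\qquad(a\in V,\ j\leq0).
\end{equation}
\end{lemma}
\begin{proof}
The twisted Jacobi identity is equivalent to the two conditions
\begin{equation}\label{eq:axioms}
\begin{gathered}
(z_1-z)^N[Y(a,z_1),Y(b,z)]=0,\\
\bigl((z_1-z)^NY(a,z_1)Y(b,z)\bigr)\big|_{z_1=z+t}=t^NY(Y(a,t)b,z)
\end{gathered}
\end{equation}
for $N\gg0$; see, for example, \cite{Ba16}. Let $R=\exp\sum_{n\geq1}c_nL_n$ be the
operator on $V$ attached to the change of variable $t\mapsto(1-pt)^{-1/p}-1$, and
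put $R_z=z^{L_0}Rz^{pL_0}$. Huang's formula \cite[Section~6.5]{FBZ04} gives
\[
R_zY(a,t)R_z^{-1}=Y(R_{z_1}a,z_1-z),\qquad z_1=z(1-pz^pt)^{-1/p}.
\]
Put $X(a,z)=Y(R_za,z)=\sum_ja[j]z^j$ on $M$. Since $R_z$ is invertible,
\eqref{eq:axioms} is equivalent to the locality of the fields $X(a,z)$ together
with
\[
\bigl((z_1-z)^NX(a,z_1)X(b,z)\bigr)\big|_{z_1=z(1-pz^pt)^{-1/p}}
=z^N\bigl((1-pz^pt)^{-1/p}-1\bigr)^NX(Y(a,t)b,z).
\]
Setting $z_1=yz$ and $\eta=z^pt$, and comparing powers of $z$, gives (M2).
Conversely, assume (M2) and let $a$ be an eigenvector of $\tau$. The third
expansion bounds the order of the pole of $\Psi$ at $y=1$ independently of $v$ and
$j$. Multiplying by $(y-1)^N$ then recovers both conditions. The remaining module
axioms become (M1).

Finally, $X(a,z)$ is $z^{(p+1)\Delta_a}Y(a,z)$ plus a sum of terms
$z^{pn}z^{(p+1)\Delta_c}Y(c,z)$ with $n\geq1$ and $\Delta_c=\Delta_a-n$. Induction
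on $\Delta_a$ shows that \eqref{eq:whit} and \eqref{eq:whit2} are equivalent.
\end{proof}

\subsection{Extension to the completion}
Let $M\in\Wh^\sigma_p(V,x)$ and put $\varepsilon=1/(2m)$, so that
$2\varepsilon\leq p$. For $\nu\in\mathbb R$, let $B_\nu$ be the span of the vectors
\[
\xi^1[j_1]\cdots\xi^r[j_r]w,\qquad\xi^i\in\ker x,\quad\sum_i(j_i-\varepsilon)\leq\nu,
\]
where $w$ runs over the Whittaker vectors. Then $M=\bigcup_\nu B_\nu$.

\begin{lemma}\label{lem:estimate}
We have $B_\nu=0$ for $\nu<0$, and
\begin{equation}\label{eq:estimate}
a[j]B_\nu\subseteq B_{\nu+j-\varepsilon n}\qquad(a\in F^nV).
\end{equation}
\end{lemma}
\begin{proof}
By the residue theorem applied to (M2), the commutator $[a[l],b[l']]$ is a linear
combination of the operators $(a_{(n)}b)[l+l'-p(n+1)]$ with $n\geq0$. Suppose that
$\sum_i(j_i-\varepsilon)<0$. Then some $j_i\leq0$, and $\xi^i[j_i]w=0$. Move this
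factor to the right. A commutator replaces two factors with indices $l,l'$ either
by one factor with index at most $l+l'-p$, or by a scalar. The scalar vanishes
unless $l+l'\geq p$. Since $p\geq2\varepsilon$, the sum $\sum_i(j_i-\varepsilon)$
does not increase. Induction on $r$ proves the first claim.

The inclusion \eqref{eq:estimate} is clear for $n\leq1$. In general we use
induction on the length of a monomial. Let $a=\xi_{(-q-1)}b$ with
$b\in F^{n-2q-1}V$, and let $v\in B_\nu$. Consider the function $\Psi$ in (M2) for
$\xi,b,v$ and the index $j-pq$. All coefficients of its first expansion lie in
\[
B_{\nu+j-pq-\varepsilon(n-2q)}\subseteq B_{\nu+j-\varepsilon n}.
\]
Hence $\Psi$ takes values in this subspace. The coefficient of $\eta^q$ in its
third expansion is $a[j]v$.
\end{proof}

\begin{theorem}\label{thm:local}
Let $(V,\sigma,x)$ and $(V',\sigma',x')$ be as above, with the same $p$. Let
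$\varphi:\widehat{V'}_{x'}\to\widehat V_x$ be an isomorphism with
$\varphi\tau'=\tau\varphi$. Then $\varphi$ induces an isomorphism of categories
\[
\Wh^\sigma_p(V,x)\cong\Wh^{\sigma'}_p(V',x')
\]
which preserves underlying vector spaces, submodules and Whittaker vectors.
\end{theorem}
\begin{proof}
Choose $m$ suitable for both algebras. Let $M\in\Wh^\sigma_p(V,x)$, let
$v\in B_\nu$, and suppose that $\varepsilon n>\nu+j$. By
Lemma~\ref{lem:estimate}, $a[j]v=0$ for $a\in F^nV$. Thus $a\mapsto a[j]v$ extends
continuously to $\widehat V_x$, where $M$ is discrete. The extension satisfies (M1),
\eqref{eq:whit2} and \eqref{eq:estimate}.

The function $\Psi$ in (M2) is determined by its first expansion. Hence it is
bilinear in $a,b$, and it vanishes if $a$ or $b$ lies in $F^nV$. So it also extends
to $a,b\in\widehat V_x$. Each coefficient of the three series in (M2) is continuous
in $(a,b)$. Therefore (M2) holds on $\widehat V_x$.

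It follows that the operators $\varphi(a)[j]$, $a\in V'$, satisfy (M1) and (M2). By
Lemma~\ref{lem:coordinate} they make $M$ a $\sigma'$-twisted $V'$-module. The images
of both $V$ and $V'$ are dense in $\widehat V_x$. So the two structures have the
same submodules, homomorphisms and Whittaker vectors. In particular, $M$ lies in
$\Wh^{\sigma'}_p(V',x')$. The inverse functor is given by $\varphi^{-1}$, because a
continuous extension is unique.
\end{proof}

\begin{corollary}\label{cor:restriction}
Let $U\subseteq V$ be a vertex subalgebra stable under $\sigma$ and the $L_n$.
Suppose that the differentials at $x$ of the elements of $U$ span
$T(\widehat V_x)$. Then every $U$-submodule of a module in $\Wh_p^\sigma(V,x)$ is a
$V$-submodule.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:filtration}, $V=U+F^nV$ for all $n$. Now apply
Lemma~\ref{lem:estimate}.
\end{proof}

\begin{remark}
The matrices $A(\xi,\eta)$ and $B(t,d)$ in \cite[Sections~5 and~6]{AY26} are the
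Jacobian matrices of the two embeddings used there. So
Corollary~\ref{cor:restriction} extends the submodule correspondence of that paper
to all vertex algebras considered in this section.
\end{remark}

\section{Formal free field realizations of $\W^\kappa(\g,f)$}

In this section we prove that neither reduction of Section~2 changes the slice,
and we use this to compute the completions of $\W^\kappa(\g,f)$.

\subsection{Hamiltonian reduction and slices}
We treat two situations together.
\begin{enumerate}
\item[(a)] $C$ is the complex of Subsection~\ref{ss:DS}, $U=\W^\kappa(\g,f)$, and
$x\in X_U=\mathbb S_f$.
\item[(b)] $C$ is the complex of Subsection~\ref{ss:par}, $U=V^{\kappa'}(\fl)$, and
$x\in X_U=\fl$ satisfies $\g^x\subseteq\fl$.
\end{enumerate}
In both cases $\fn\cap\g^x=0$. In case (a) this holds because $x\in f+\g_{\geq0}$
and $\ad f$ is injective on $\g_{>0}$.

Extend $x$ to a point of $X_C$ by zero on the free fields, and put
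$A=\widehat C_x$. The classes of the $db_\alpha$ in $R_C$ vanish on $X_U$. Hence
$x\circ d=0$, and $d$ extends to a derivation of $A$ preserving the filtration.
The space $T=T(A)$ is a complex $T_{-1}\to T_0\to T_1$, with $T_{-1}=\fn$ and
$T_1=\fn^*$ in perfect duality. The radical of $\omega$ is $\g^x\subseteq T_0$.

\begin{lemma}\label{lem:linear}
There is an acyclic subcomplex $E_0\subseteq T$ on which $\omega$ is nondegenerate,
with $E_0^\perp\subseteq T_0$. The map $T(\widehat U_x)\to H^0(T)\cong E_0^\perp$ is
bijective, and its inverse is restriction of differentials to $X_U$.
\end{lemma}
\begin{proof}
Up to sign, $d:\g\to\fn^*$ sends $a$ to $(x|[a,\,\cdot\,])$. It is surjective
because $\fn\cap\g^x=0$. Choose $T'\subseteq T_0$ which $d$ maps isomorphically
onto $T_1$. Since $d$ is skew for $\omega$, the space $dT_{-1}$ is isotropic, and
$(b,a)\mapsto\omega(db,a)$ is a perfect pairing of $T_{-1}$ with $T'$. Thus we may
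take
\[
E_0=T_{-1}\oplus dT_{-1}\oplus T'\oplus T_1 .
\]
Restriction to $X_U$ annihilates $dT_{-1}$. It is a left inverse of
$T(\widehat U_x)\to H^0(T)$, by (W1) in case (a) and by the definition of $\hat a$
in case (b). Finally, $\dim H^0(T)=\dim T_0-2\dim\fn=\dim X_U$.
\end{proof}

In particular, restriction of linear functions to $X_U$ identifies $\g^x$ with the
radical in $T(\widehat U_x)$.

\begin{proposition}\label{prop:reduction}
There is an isomorphism
\[
\Sl(\widehat U_x)\cong\Sl\bigl(\widehat{V^\kappa(\g)}_x\bigr)
\]
which induces the identity on $\g^x$. In case \textup{(a)} with $\g$ simple, it
matches the closed ideals defined by $H_f(I)$ and by $I$, for every graded ideal
$I\subset V^\kappa(\g)$.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:split}, write $A=\widehat\F(E_0)\hot K$. We make all choices
homogeneous for the ghost degree, and identify $E_0$ with its lift. By
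Lemma~\ref{lem:filtration}, $\gr K=\F(E_0^\perp)$, so $K$ lies in ghost degree zero.
Put $P=\gr A$.

\emph{Step 1: the linear differential.}
There is a quadratic element $q\in\F(E_0)$ such that $d_0=q_{(0)}$ acts on $E_0$
by the differential of $T$. It annihilates $K$, and $d_0^2=0$. Extend a
contracting homotopy of $E_0$ to a derivation of the polynomial superalgebra in
the creation operators of $E_0$. This derivation commutes with $\partial$, and its
supercommutator with $d_0$ is the polynomial degree. Hence $H^\bullet(A,d_0)=K$, and
$(P/\partial P,d_0)$ is exact in nonzero ghost degrees.

\emph{Step 2: $d$ is conjugate to $d_0$.}
By Theorem~\ref{thm:split}(2), $d-d_0$ agrees on $E_0$ with $r_{(0)}$ for some
$r\in F^3A$ of ghost degree one. The derivation $d-d_0-r_{(0)}$ annihilates $E_0$,
so it preserves $K$. It has degree one, so it annihilates $K$. Thus $d=(q+r)_{(0)}$.

Suppose that $r\in F^nA$ with $n\geq3$, and let $\bar r\in\gr^nA$ be its class. We
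have
\[
0=d^2=(d_0r)_{(0)}+r_{(0)}^2,\qquad r_{(0)}^2E_0\subseteq F^{2n-3}A\subseteq F^nA .
\]
Therefore $(d_0\bar r)_{(0)}E_0=0$ in $\gr^{n-1}A$. Since $d_0\bar r$ has ghost degree
two, Lemma~\ref{lem:exact} gives $d_0\bar r\in\partial P$. By Step~1, there is
$u\in F^nA$ of ghost degree zero with $r\equiv d_0u$ modulo $\partial A+F^{n+1}A$.
By skew-symmetry,
\[
(\exp u_{(0)})(q+r)\equiv q+r-d_0u\equiv q\pmod{\partial A+F^{n+1}A}.
\]
The zero modes of $\partial A$ vanish. So after conjugating $d$ by $\exp u_{(0)}$
we may take $r\in F^{n+1}A$. In the limit, $d$ is conjugate to $d_0$ by an inner
automorphism which is trivial on $\gr A$. Changing the lift of $E_0$ accordingly,
we may assume that $d=d_0$.

\emph{Step 3: the isomorphism.}
We now have homomorphisms $U\to H^0(C,d)\to H^0(A,d)=K$. The last identification is
given by the constant term operator $\pi$. By Lemma~\ref{lem:linear}, the resulting
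map $\widehat U_x\to K$ is bijective on cotangent spaces. Hence the composite
\[
\F(T(\widehat U_x))\twoheadrightarrow\gr\widehat U_x\to\gr K=\F(E_0^\perp)
\]
is bijective, and $\widehat U_x\cong K$. Thus $A$ is obtained both from
$\widehat U_x$ and from $\widehat{V^\kappa(\g)}_x$ by tensoring with nondegenerate
free fields. Theorem~\ref{thm:split}(3) gives the isomorphism of slices.

\emph{Step 4: ideals.}
The closure of $C(I)$ is $\widehat\F(E_0)\hot J$ for a closed ideal $J$ of $K$, and
$\pi C(I)$ is dense in $J$. Let $J'\subseteq J$ be the closure of the image of
$H_f(I)$. It is an ideal of $K$, and we must show that $J'=J$.

Let $C(I)_+$ be the span of the vectors $a_{(n)}c$ with $a\in F^1C$, $c\in C(I)$
and $n<0$. Define $J_+$ in the same way inside $K$. The quotient $C(I)/C(I)_+$ is
the fibre of $\bar I$ at $x$. By (W2), $C(I)$ is therefore the sum of $C(I)_+$ and
the cocycles of degree zero. For $u,u'\in\F(E_0)$, $a\in K$ and $b\in J$,
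\[
\pi\bigl((u\otimes a)_{(n)}(u'\otimes b)\bigr)=\sum_l\pi(u_{(l)}u')\,a_{(n-l-1)}b .
\]
If $u$ has positive order, only $l\geq0$ contributes. If $u=\vac$, only $l=-1$
does. It follows that $\pi C(I)_+$ lies in the closure of $J_+$, so $J'+J_+$ is
dense in $J$. Now if $J\subseteq J'+F^nK$, then $J_+\subseteq J'+F^{n+1}K$, and so
$J\subseteq J'+F^{n+1}K$. By induction, $J=J'$.
\end{proof}

\subsection{The decomposition theorem}\label{ss:data}
Let $\sigma$ be an automorphism of $\g$ of finite order which preserves $(\,|\,)$
and $\kappa$ and fixes $e,h,f$. It acts on $\W=\W^\kappa(\g,f)$. Put
\[
\theta=\sigma\exp\bigl(-\pi i(p+1)\ad h\bigr).
\]
The operator $\tau$ of \eqref{eq:tau} acts on $\g\subset C$ by $\zeta\theta$. Hence
$x\in\mathbb S_f$ satisfies $x\circ\tau=x$ if and only if $\theta x=\zeta x$. Fix
such an $x$. Put $\fl=\g^{x_s}$, and define $\kappa'$ by \eqref{eq:level}.

We have $\theta x_s=\zeta x_s$ and $\theta x_n=\zeta x_n$, so $\theta$ preserves
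$\fl$. By the graded Jacobson--Morozov theorem, there is a triple $(e',h',x_n)$ in
$\fl$ with $\theta h'=h'$ and $\theta e'=\zeta^{-1}e'$. It is zero if $x_n=0$. We
use this triple to define $\W'=\W^{\kappa'}(\fl,x_n)$.

Choose a $\tau$-stable complement $E$ to the radical $\g^x$ in
$T(\widehat\W_x)=T_x^*\mathbb S_f$. It is symplectic, of dimension
$\dim\g^f-\dim\g^x$. Define
\begin{equation}\label{eq:sigma}
\sigma'|_{\fl}=\theta\exp\bigl(\pi i(p+1)\ad h'\bigr),\qquad
\sigma'|_E=e^{-\pi i(p+1)}\,\tau|_E .
\end{equation}
The first map fixes $e',h',x_n$, and the second preserves $\omega$. Thus $\sigma'$ is
an automorphism of finite order of $V'=\F(E)\otimes\W'$. Let $\tau'$ be attached to
it by \eqref{eq:tau}. If $\sigma=1$ and $p$ is an odd integer, then $\theta$, $\tau$
and $\sigma'$ are trivial, and every $x\in\mathbb S_f$ is allowed.

\begin{theorem}\label{thm:formal}
There is an isomorphism
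\[
\varphi:\widehat\F(E)\hot\widehat{\W'}_0\longrightarrow\widehat\W_x
\]
with $\varphi\tau'=\tau\varphi$. Suppose that $\g$ is simple, $x$ is nilpotent, and
$I\subset V^\kappa(\g)$ is a $\sigma$-stable graded ideal. Then $\varphi$ can be chosen
to map the closure of $\F(E)\otimes H_x(I)$ onto the closure of $H_f(I)$.
\end{theorem}
\begin{proof}
We have isomorphisms
\[
\Sl(\widehat\W_x)\cong\Sl\bigl(\widehat{V^\kappa(\g)}_x\bigr)
\cong\Sl\bigl(\widehat{V^{\kappa'}(\fl)}_x\bigr)
\cong\Sl\bigl(\widehat{V^{\kappa'}(\fl)}_{x_n}\bigr)
\cong\Sl(\widehat{\W'}_0).
\]
The first and the last are Proposition~\ref{prop:reduction} in case (a). The second
is the same proposition in case (b), for any parabolic subalgebra with Levi factor
$\fl$. The third is induced by $a\mapsto a+(x_s|a)\vac$, which is an automorphism
of $V^{\kappa'}(\fl)$ because $(x_s|[\fl,\fl])=0$. Each of them induces the identity
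on $\g^x=\fl^{x_n}$. The space $T(\widehat{\W'}_0)$ has dimension $\dim\fl^{x_n}$, so
it equals its radical. Hence $\Sl(\widehat{\W'}_0)=\widehat{\W'}_0$.

Theorem~\ref{thm:split}(1) now gives an isomorphism $\varphi$ which induces the
identity on $E\oplus\g^x$. If $x$ is nilpotent, the two middle steps are trivial,
and $\varphi$ matches the two ideals by Proposition~\ref{prop:reduction}.

By \eqref{eq:sigma}, $\tau$ and $\tau'$ agree on $E$, and both act on $\g^x$ by
$\zeta\theta$. So the $\zeta$-dilations $\tau$ and $\varphi\tau'\varphi^{-1}$ agree on
$T(\widehat\W_x)$. In the presence of $I$, both preserve the closure of $H_f(I)$,
since $I$ is graded and stable under $\sigma$ and $G$. By Lemma~\ref{lem:average}, we
can modify $\varphi$ so that $\varphi\tau'=\tau\varphi$.
\end{proof}

\section{Whittaker modules for $\W^\kappa(\g,f)$ and its quotients}

In this section we combine the results of Sections~4 and~5. We keep the notation of
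Subsection~\ref{ss:data}.

\subsection{The isomorphism of categories}
\begin{theorem}\label{thm:main}
There is an isomorphism of categories
\[
\Wh^\sigma_p\bigl(\W^\kappa(\g,f),x\bigr)\cong
\Wh^{\sigma'}_p\bigl(\F(E)\otimes\W^{\kappa'}(\fl,x_n),0\bigr)
\]
which preserves underlying vector spaces, submodules and Whittaker vectors.

Suppose that $\g$ is simple and $x$ is nilpotent. Let $V=V^\kappa(\g)/I$, where the
ideal $I$ is stable under $\sigma$ and the $L_n$, $n\geq0$. Then the isomorphism can
be chosen so that modules for $H_f(V)$ correspond to modules for
$\F(E)\otimes H_x(V)$.
\end{theorem}
\begin{proof}
The first claim follows from Theorems~\ref{thm:local} and~\ref{thm:formal}. An ideal
stable under the $L_n$ is stable under $R_z$. So it acts by zero if and only if
$a[j]=0$ for all $j$ and all $a$ in its closure. The second claim now follows from
Theorem~\ref{thm:formal}.
\end{proof}

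At noncritical level every ideal is stable under the $L_n$.

\begin{remark}
The pair $(\W',\sigma')$ is of the same kind as $(\W,\sigma)$, so the theorem can be
applied to it in turn. By Lemma~\ref{lem:generators}, a Whittaker vector of order $p$
and type $0$ lies in $\Omega_{p'}$ for some $p'<p$. This process is analogous to the
Babbitt--Varadarajan reduction of a formal connection \cite{BV83}, where each step
passes either to a Levi subalgebra or to a larger nilpotent orbit.
\end{remark}

From now on $\g$ is simple and $\sigma=1$.

\subsection{Inverse Hamiltonian reduction of modules}
\begin{corollary}\label{cor:inverse}
Let $V=V^k(\g)/I$, with $I$ stable under the $L_n$. Let $f'$ be nilpotent and
$f\in\overline{Gf'}$, and choose $x\in\mathbb S_f\cap Gf'$. Let $M$ be a finitely
generated $H_{f'}(V)$-module. For every sufficiently large odd integer $p$, the space
$\F(E)\otimes M$ is a Whittaker $H_f(V)$-module of order $p$ and type $x$. Its
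submodules are the spaces $\F(E)\otimes M'$, with $M'$ a submodule of $M$.

If $M$ is generated by vectors annihilated by all positive modes, every odd $p\geq1$
is allowed.
\end{corollary}
\begin{proof}
The intersection $\mathbb S_f\cap Gf'$ is nonempty because $G\mathbb S_f$ is an open
neighbourhood of $f$. We have $H_x(V)\cong H_{f'}(V)$, and $\sigma'=1$ for odd $p$.
By Lemma~\ref{lem:generators}, the generators $v$ of $M$ give Whittaker vectors
$\vac\otimes v$ of type $0$ when $p$ is large, and for every $p$ in the last case.
The $\F(E)\otimes H_x(V)$-submodules of $\F(E)\otimes M$ have the stated form. Now
apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{Whittaker modules of regular semisimple type}
The $\sigma'$-twisted modes of $E$ satisfy
$[\xi(n),\eta(n')]=\omega(\xi,\eta)\delta_{n+n',0}$. Let $\mathbb D_E$ be the Weyl
algebra generated by the modes with $|n|<p/2$. They span a finite-dimensional space.

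\begin{lemma}\label{lem:fock}
Let $U$ be $\W'$ or one of its quotients in Theorem~\ref{thm:main}. Then
$\Wh_p^{\sigma'}(\F(E)\otimes U,0)$ is equivalent to the category of objects of
$\Wh^{\sigma'}_p(U,0)$ with a commuting action of $\mathbb D_E$. The equivalence
preserves Whittaker vectors and lattices of submodules.
\end{lemma}
\begin{proof}
On a module $M$ in the first category, the operators $\xi(n)$ with $n\geq p/2$ are
locally nilpotent, and almost all of them annihilate a given vector. Let $M_0$ be
their common kernel. By the algebraic Stone--von Neumann theorem,
\[
M=\CC[\xi(n):n\leq-p/2]\otimes M_0,
\]
and the same holds for every submodule. The space $M_0$ is stable under $U$ and
$\mathbb D_E$. By Lemma~\ref{lem:generators}, the Whittaker vectors of $M$ are the
Whittaker vectors of the $U$-module $M_0$. They generate $M$ if and only if they
generate $M_0$. The displayed formula defines the inverse functor.
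\end{proof}

\begin{theorem}\label{thm:semisimple}
Let $k\neq-h^\vee$. Let $x\in\mathbb S_f$ be regular semisimple with
$\theta x=\zeta x$, and put $\ft=\g^x$. Let $\mathbb D_{\ft}$ be the Weyl algebra
generated by the $\theta$-twisted Heisenberg modes $a(n)$, with $a\in\ft$ and
$0<|n|<p$. Then $\Wh_p(\W^k(\g,f),x)$ is equivalent to the category of modules over
\[
\mathbb D=\mathbb D_E\otimes\mathbb D_{\ft}\otimes\operatorname{Sym}(\ft^\theta).
\]
The equivalence sends a module to its space of Whittaker vectors. In particular, the
irreducible modules are parametrized by an irreducible
$\mathbb D_E\otimes\mathbb D_{\ft}$-module and a linear functional on $\ft^\theta$.
\end{theorem}
\begin{proof}
Here $\W'$ is the Heisenberg vertex algebra of $\ft$ with the nondegenerate form
$\kappa'=(k+h^\vee)(\,|\,)$, and $\sigma'|_{\ft}=\theta$. Apply Theorem~\ref{thm:main}
and Lemma~\ref{lem:fock}. Then apply the proof of that lemma to the modes $a(n)$ with
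$n\geq p$. The modes with $|n|<p$ generate
$\mathbb D_{\ft}\otimes\operatorname{Sym}(\ft^\theta)$. By Schur's lemma in countable
dimension, the centre of $\mathbb D$ acts by scalars on every irreducible module.
\end{proof}

\begin{remark}
The universal module for \eqref{eq:whit} corresponds to $\mathbb D$ itself, so it is
irreducible exactly when $\mathbb D=\CC$. For example, let $f$ be principal and
$p=1/\mathsf h$, where $\mathsf h$ is the Coxeter number. Then $E=0$. A point $x\neq f$
with $\theta x=\zeta x$ is a cyclic element in the sense of Kostant, and $\theta$ acts
on $\ft$ as a Coxeter element. Hence $\mathbb D=\CC$. This is the Gaiotto case
mentioned at the end of \cite{AY26}.
\end{remark}

\subsection{Whittaker modules at admissible level}
Let $k$ be admissible. By \cite{Ar15a}, $X_{L_k(\g)}=\overline{\mathbb O}_k$ for a
nilpotent orbit $\mathbb O_k$, and
$X_{H_f(L_k(\g))}=\overline{\mathbb O}_k\cap\mathbb S_f$. Hence every type is
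nilpotent, and Theorem~\ref{thm:main} applies to all Whittaker modules for
$H_f(L_k(\g))$. The case $f=0$ is $L_k(\g)$ itself.

\begin{theorem}\label{thm:admissible}
Let $x\in\mathbb O_k\cap\mathbb S_f$ with $\theta x=\zeta x$, and put
$U=H_x(L_k(\g))$. Then $U$ has finitely many irreducible $\sigma'$-twisted modules.
The irreducible modules in $\Wh_p(H_f(L_k(\g)),x)$ are
\[
\CC[\xi(n):n\leq-p/2]\otimes P\otimes N,
\]
where $P$ is an irreducible $\mathbb D_E$-module and $N$ is an irreducible
$\sigma'$-twisted $U$-module. Distinct pairs of isomorphism classes give
non-isomorphic modules.
\end{theorem}
\begin{proof}
Since $X_U$ is a point, $R_U$ is finite-dimensional. Let $M\neq0$ be a twisted
$U$-module. There is a least $q\geq0$ with $\Omega_q(M)\neq0$, because the ratios
$n/\Delta_a$ for the strong generators form a discrete set. Suppose that $q>0$. The
nilpotent maximal ideal of $R_U$ annihilates a nonzero vector of $\Omega_q(M)$, and
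this vector lies in $\Omega_{q'}(M)$ for some $q'<q$. So $q=0$.

The zero modes act on $\Omega_0(M)$ through the twisted Zhu algebra. This algebra is
finite-dimensional, since its associated graded algebra is a quotient of $R_U$.
Hence there are finitely many irreducible twisted modules, and they all lie in
$\Wh_p^{\sigma'}(U,0)$. Moreover, the eigenvalues of $L_0$ on the spaces $\Omega_0(M)$
lie in a finite set $\Sigma$ independent of $M$.

An $L_0$-eigenvector in $\Omega_0(M)$ generates a submodule with finite-dimensional
weight spaces. Among its nonzero submodules, choose one whose weight spaces with
weights in $\Sigma$ have the least total dimension. These weight spaces generate an
irreducible submodule. Thus every nonzero twisted module contains an irreducible one.

Now let $M$ be irreducible under commuting actions of $\mathbb D_E$ and $U$. It
contains an irreducible $U$-submodule $N$, and $\operatorname{End}_U(N)=\CC$. Hence
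$M=\Hom_U(N,M)\otimes N$, with the first factor irreducible over $\mathbb D_E$.
Conversely, every such tensor product is irreducible and determines its factors.
Theorem~\ref{thm:main} and Lemma~\ref{lem:fock} complete the proof.
\end{proof}

\begin{remark}
Suppose that $\mathbb O_k$ is the principal orbit. Then $\sigma'|_{\g}$ is inner and
fixes a principal triple, so it is trivial for every $p$. The algebra $U$ is the
simple rational $W$-algebra $\W_k(\g)$ \cite{Ar07,Ar15b}. So $N$ runs over the
irreducible modules of a minimal model. For $L_k(\mathfrak{sl}_2)$, Whittaker modules
were constructed from Virasoro minimal models in \cite{A19}.
\end{remark}

\end{document}
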